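\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\FOLL}{\mathsf{FOLL}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\qAC}{\mathsf{qAC}}
\newcommand{\NTISP}{\mathsf{NTISP}}
\newcommand{\CSM}{\mathrm{CSM}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vG}{\mathbf{G}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Cayley Group Membership is in $\FOLL$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding whether an element of a finite group, given by
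its multiplication table, is generated by a given subset. Fleischer placed this
problem in $\qAC^0$. Circuits of polynomial size and depth $\bigO(\log\log n)$,
that is, $\FOLL$ circuits, were known for solvable groups, and the general case
was open. We show that the problem is in $\FOLL$ for all finite groups, and that
it has constant-depth circuits of size $2^{\bigO(\log^{1+\varepsilon}n)}$ for
every $\varepsilon>0$. Both bounds extend to every variety of finite semigroups
with the poly-logarithmic circuits property. The reason is that, over any
generating set of a group of order $N$, every element has a straight-line
program of poly-logarithmic length which uses a constant number of registers.
We also show that length $\bigO(\log N\,(\log\log N)^2)$ suffices when the
number of registers is unrestricted. This improves the $\bigO(\log^2N)$ bound of
Babai and Szemer\'edi and is optimal up to the factor $(\log\log N)^2$.
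\end{abstract}

\section{Introduction}

For a class $\vV$ of finite semigroups, the \emph{Cayley semigroup membership
problem} $\CSM(\vV)$ is the following decision problem.

\begin{center}
\begin{tabular}{ll}
\hline
\textsf{Input}: & The multiplication table of some $S\in\vV$, a subset $X\subseteq S$, and $t\in S$\\
\textsf{Question}: & Is $t$ a product of elements of $X$?\\
\hline
\end{tabular}
\end{center}

\noindent
We are mainly concerned with the class $\vG$ of all finite groups. Throughout,
$N$ is the number of elements of $S$ and $n$ is the length of the input.

Parallel algorithms for this problem search for a short computation of $t$ from
$X$. Two parameters of the computation matter. If its \emph{length} is
poly-logarithmic, all candidates can be tried by a constant-depth circuit of
quasi-polynomial size. If it also stores only a \emph{constant number} of
elements at any time, it has polynomially many configurations, and repeated
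squaring gives an $\FOLL$ circuit. We obtain new bounds on both parameters for
arbitrary finite groups.

\subparagraph{Related Work.}
The unrestricted problem is $\mathsf{NL}$-complete~\cite{JLL}, whereas
$\CSM(\vG)$ is in deterministic log-space~\cite{BM,Reingold}. Barrington, Kadau,
Lange and McKenzie~\cite{BKLM} introduced $\FOLL$ and showed that it contains
the problem for Abelian groups and some further solvable groups.
Fleischer~\cite{F18,F22} proved $\CSM(\vG)\in\qAC^0$. He used the Reachability
Lemma of Babai and Szemer\'edi~\cite{BS}, which provides straight-line programs
of length $\bigO(\log^2N)$. He also asked whether $\FOLL$ algorithms exist for
all classes of semigroups with poly-logarithmic circuits, $\vG$ being one of
them.

Collins, Grochow, Levet and Wei\ss~\cite{CGLW} handled nilpotent groups in
$\FOLL$. For arbitrary groups they gave an algorithm with $\bigO(\log^2n)$
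nondeterministic bits, which leads to constant-depth circuits of size
$2^{\bigO(\log^2n)}$. The closest work to ours is by Stober, Thumm and
Wei\ss~\cite{STW}. For solvable groups, they obtained an $\FOLL$ algorithm and
programs of length $\bigO(\log N)$. For varieties of semigroups, they reduced
Fleischer's question to the case of groups. In the presence of non-solvable
groups, their length bound remains $\bigO(\log^2N)$. Whether this bound is
optimal was asked in~\cite{FSTW}.

A second line of work concerns the product replacement algorithm. Lubotzky and
Pak~\cite{LP} observed that it mixes rapidly if automorphism groups of free
groups have Kazhdan's property~(T). Kaluba, Kielak and Nowak~\cite{KKN}
established this property, with explicit constants, in all large ranks. For a
group with $k$ generators, Marcinkowski and Mizerka~\cite{MM} showed that a
variant of the algorithm produces an almost uniform element in
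$\bigO(k^2\log N)$ steps. This gives short programs with few registers when $k$
is bounded. However, the algorithm keeps a whole generating tuple in its
registers, and $k$ can be as large as $\log N$.

\subparagraph{Our Contributions.}
We prove two new versions of the Reachability Lemma, neither of which uses
inversion as an operation. The first gives programs of length
$\bigO(\log^{2+\varepsilon}N)$ with a constant number of registers
(Theorem~\ref{thm:narrow}). The second gives programs of length
$\bigO(\log N\,(\log\log N)^2)$ (Theorem~\ref{thm:short}).

It follows that $\CSM(\vG)$ is in $\FOLL$, and that it has constant-depth
circuits of size $2^{\bigO(\log^{1+\varepsilon}n)}$ (Theorem~\ref{thm:main}).
Together with the reduction in~\cite{STW}, this answers Fleischer's question for
all varieties (Corollary~\ref{cor:varieties}).

We use product replacement on a number of registers that is too small to hold a
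generating set, and multiply the generators in from outside. To each subgroup we
associate a space of invariant functions on the register contents. The main
step shows that any two of these spaces are almost orthogonal modulo their
intersection, with an error that is exponentially small in the number of
registers and independent of the group. We rely on the theorem of~\cite{KKN},
whose proof is computer-assisted, but not on the classification of finite simple
groups.

\section{Preliminaries}

\subparagraph{Algebra.}
Logarithms are to base $2$, and $[w]=\{1,\dots,w\}$. A \emph{variety} is a class
of finite semigroups closed under subsemigroups, quotients and finite direct
products. In a finite group, the subsemigroup $\gen X$ generated by a non-empty
set $X$ is a subgroup. By Lagrange's theorem, every generating set of a group of
order $N\ge2$ contains a generating set of at most $\log N$ elements.

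A \emph{program} over $X$ is a sequence of instructions of the forms
$r_i\gets x$ with $x\in X$ and $r_i\gets r_j\cdot r_l$, in which no register is
read before it is written. It \emph{computes} the elements held by the registers
at the end. In the terminology of~\cite{F18}, a program with $L$ instructions
and $w$ registers is a Cayley circuit of size $L$ and width at most $w$. A class
has the \emph{poly-logarithmic circuits property} if, for all its members $S$
and all $X\subseteq S$, each element of $\gen X$ has a program of length
$\polylog|S|$.

\subparagraph{Complexity.}
Boolean circuits have unbounded fan-in, and negations are not counted. The class
$\qAC^0$ allows constant depth and size $2^{\polylog n}$. The class $\FOLL$
allows depth $\bigO(\log\log n)$ and polynomial size. We write
$\NTISP(\polylog n,\log n)$ for the problems accepted by a nondeterministic
random-access machine in poly-logarithmic time and, simultaneously, logarithmic
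space. This class is contained in uniform $\FOLL$~\cite{CGLW}. The set $X$ is
encoded by its characteristic vector.

\subparagraph{Nielsen Moves.}
Let $G$ be a finite group of order $N$. We equip $\mathbb C^{G^w}$ with the
standard inner product. A permutation $\pi$ of $G^w$ is identified with the
unitary operator $f\mapsto f\circ\pi$. For distinct $i,j\in[w]$ and $g\in G$, we
use the following permutations of tuples $(r_1,\dots,r_w)$:
\[
 \rho_{ij}\colon r_j\gets r_jr_i,\qquad
 \lambda_{ij}\colon r_j\gets r_ir_j,\qquad
 \sigma_i(g)\colon r_i\gets r_ig.
\]
The $\rho_{ij}$ and $\lambda_{ij}$ are the \emph{Nielsen moves}. The operators
$\sigma_1,\dots,\sigma_w$ are pairwise commuting representations of $G$, and
$\rho_{ij}$ and $\lambda_{ij}$ commute with $\sigma_l(g)$ for $l\notin\{i,j\}$.
Both $\sigma_i(g)\rho_{ij}f$ and $\rho_{ij}\sigma_i(g)\sigma_j(g)f$ are obtained
by evaluating $f$ with $(r_i,r_j)$ replaced by $(r_ig,\,r_jr_ig)$. Hence
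\begin{equation}\label{eq:conj}
 \sigma_i(g)\,\sigma_j(g)=\rho_{ij}^{-1}\,\sigma_i(g)\,\rho_{ij}.
\end{equation}

Let $U$ be the space of functions fixed by all Nielsen moves, and let $P$ be the
orthogonal projection onto $U$. The Nielsen moves are the standard generators of
$\mathrm{SAut}(F_w)$, acting on $G^w=\mathrm{Hom}(F_w,G)$. It is shown
in~\cite{KKN} that the Laplacian of these generators and their inverses,
$4w(w-1)$ elements in all, has spectral gap $\Omega(w)$ in every unitary
representation. We use this in the following form.

\begin{theorem}[Kaluba, Kielak and Nowak]\label{thm:KKN}
There is an absolute constant $\kappa$ such that, for all sufficiently large
$w$, all finite groups $G$ and all $f\in\mathbb C^{G^w}$,
\[
 \norm{f-Pf}^2\le\kappa w\,\avg_s\norm{sf-f}^2,
\]
where $s$ ranges over the Nielsen moves.
\end{theorem}

\section{Invariant Functions}

From now on, $w$ is even and at least $w_0$, and $\delta=2^{-w/5}$. Here
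$w_0\ge400$ is an absolute constant, large enough for Theorem~\ref{thm:KKN} and
for the proof of Lemma~\ref{lem:half}.

For a subgroup $H$ of $G$ and a set $B\subseteq[w]$, define the orthogonal
projections
\[
 E^H_i=\avg_{h\in H}\sigma_i(h),\qquad
 E^H_B=\prod_{i\in B}E^H_i,\qquad E^H=E^H_{[w]}.
\]
The superscript is omitted when $H$ is fixed. Let $U_H=\{f\in U\mid E^Hf=f\}$,
and let $\Pi_H$ be the orthogonal projection of $U$ onto $U_H$. Note that
$U_H\cap U_{H'}=U_{\gen{H,H'}}$ and that $U_G$ consists of the constant
functions.

\subsection{Averaging over Few Registers}

For a function in $U$, averaging over some of the registers has almost the same
effect as averaging over all of them.

\begin{lemma}\label{lem:few}
For every subgroup $H$, every $f\in U$ and every $B\subseteq[w]$,
\[
 \norm{E_Bf-Ef}^2\le2^{1-|B|}\,\norm{f-E_1f}^2.
\]
\end{lemma}

\begin{proof}
Let $i\ne j$, and let $v$ be any function fixed by $\rho_{ij}$ and $\rho_{ji}$.
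Consider the orthogonal projection $D=\avg_{h\in H}\sigma_i(h)\sigma_j(h)$.
By~\eqref{eq:conj}, we have $D=\rho_{ij}^{-1}E_i\rho_{ij}=\rho_{ji}^{-1}E_j\rho_{ji}$,
so
\begin{equation}\label{eq:equal}
 \norm{Dv}=\norm{E_iv}=\norm{E_jv}.
\end{equation}
Since $DE_i=DE_j=E_iE_j$, the three projections $D$, $(1-E_i)E_j$ and
$E_i(1-E_j)$ have pairwise orthogonal ranges. Therefore
\[
 \norm{(1-E_i)E_jv}^2+\norm{E_i(1-E_j)v}^2
 \le\norm v^2-\norm{Dv}^2=\norm{(1-E_i)v}^2.
\]
By~\eqref{eq:equal}, both terms on the left equal
$\norm{E_iv}^2-\norm{E_iE_jv}^2$. We conclude that
\[
 \norm{(1-E_i)E_jv}^2\le\tfrac12\norm{(1-E_i)v}^2.
\]

This applies to $v=E_Cf$ whenever $i,j\notin C$. Induction on $|C|$ gives, for
$i\notin C$,
\[
 \norm{(1-E_i)E_Cf}^2\le2^{-|C|}\norm{(1-E_i)f}^2=2^{-|C|}\norm{f-E_1f}^2,
\]
where the equality is~\eqref{eq:equal} for $v=f$. Now enlarge $B$ to $[w]$ one
index at a time. This writes $E_Bf-Ef$ as a sum of pairwise orthogonal vectors
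$(1-E_i)E_Cf$ with $|C|=|B|,\dots,w-1$. Summing the geometric series proves the
claim.
\end{proof}

The function $Ef$ need not lie in $U$. Property~(T) shows that it is very close
to $U$, which allows us to replace $E$ by $\Pi_H$.

\begin{lemma}\label{lem:half}
For every subgroup $H$, every $f\in U$ and every $B\subseteq[w]$ with
$|B|\ge w/2$,
\[
 \norm{E_Bf-\Pi_Hf}\le\tfrac\delta2\,\norm{f-\Pi_Hf}.
\]
\end{lemma}

\begin{proof}
Let $v\in U$. A Nielsen move $s$ on the registers $i,j$ fixes $E_Cv$ for
$C=[w]\setminus\{i,j\}$. Thus, by Lemma~\ref{lem:few},
\[
 \norm{sEv-Ev}^2\le4\norm{E_Cv-Ev}^2\le32\cdot2^{-w}\norm{v-Ev}^2.
\]
With $\eta^2=32\kappa w2^{-w}$, Theorem~\ref{thm:KKN} yields
$\norm{Ev-PEv}^2\le\eta^2\norm{v-Ev}^2$.

Suppose that $v\in U$ is a unit eigenvector of $PEP$ with eigenvalue $\alpha$.
Then $\norm{Ev}^2=\alpha$ and $\norm{PEv}^2=\alpha^2$, so the last inequality
reads $\alpha(1-\alpha)\le\eta^2(1-\alpha)$. Hence $\alpha=1$ or
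$\alpha\le\eta^2$. The eigenspace for $\alpha=1$ is $U_H$. It follows that
$\norm{Ev}\le\eta\norm v$ for every $v\in U$ orthogonal to $U_H$.

Apply this to $v=f-\Pi_Hf$. Using Lemma~\ref{lem:few} once more, we get
\[
 \norm{E_Bf-\Pi_Hf}=\norm{E_Bv}\le\norm{Ev}+\norm{E_Bv-Ev}
 \le\bigl(\eta+2^{1/2-w/4}\bigr)\norm v.
\]
The factor is at most $\delta/2$ if $w_0$ is large enough.
\end{proof}

\subsection{Joining Subgroups}

Two subgroups can now be averaged on disjoint halves of the registers, where
they do not interfere. This bounds the angle between their invariant spaces.
Using such angles to obtain spectral gaps is a known method; see, for
example,~\cite{EJ}.

\begin{proposition}\label{prop:angle}
For all subgroups $H$ and $H'$ of $G$, we have
$\norm{\Pi_{H'}\Pi_H-\Pi_{\gen{H,H'}}}\le\delta$.
\end{proposition}

\begin{proof}
Let $f\in U_H$ be a unit eigenvector of $\Pi_H\Pi_{H'}\Pi_H$ with eigenvalue
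$\alpha<1$, and let $v=\Pi_{H'}f$. Then $\norm v^2=\alpha$ and
$\Pi_Hv=\alpha f$, so
\[
 \norm{f-v}^2=1-\alpha,\qquad\norm{v-\Pi_Hv}^2=\alpha(1-\alpha).
\]
Split $[w]$ into two halves $B$ and $B'$, and put $v'=E^{H'}_{B'}f$. The
operators $E^H_B$ and $E^{H'}_{B'}$ commute, and the former fixes $f$. Hence it
fixes $v'$. By Lemma~\ref{lem:half} for $H'$,
\[
 \norm{v-E^H_Bv}\le\norm{v-v'}\le\tfrac\delta2\sqrt{1-\alpha}.
\]
By Lemma~\ref{lem:half} for $H$ and the triangle inequality,
\[
 \norm{v-E^H_Bv}\ge\bigl(1-\tfrac\delta2\bigr)\norm{v-\Pi_Hv}
 \ge\tfrac12\sqrt{\alpha(1-\alpha)}.
\]
Therefore $\alpha\le\delta^2$. The eigenspace for the eigenvalue $1$ is
$U_H\cap U_{H'}=U_{\gen{H,H'}}$. So the operator
$T=\Pi_{H'}\Pi_H-\Pi_{\gen{H,H'}}$ satisfies
$\norm{T^*T}=\norm{\Pi_H\Pi_{H'}\Pi_H-\Pi_{\gen{H,H'}}}\le\delta^2$.
\end{proof}

\begin{corollary}\label{cor:join}
If the subgroups $H_1,\dots,H_k$ generate $G$ and $f\in U$ is orthogonal to the
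constants, then
\[
 \sum_{j=1}^k\norm{f-\Pi_{H_j}f}^2\ge(1-\delta)^{\lceil\log k\rceil}\norm f^2.
\]
\end{corollary}

\begin{proof}
Orthogonal projections $Q,Q'$ satisfy $\norm{Q+Q'}\le1+\norm{QQ'}$. Apply this
to $\Pi_H$ and $\Pi_{H'}$ on the orthogonal complement of $U_{\gen{H,H'}}$ in
$U$. Proposition~\ref{prop:angle} gives the operator inequality
\[
 (1-\Pi_H)+(1-\Pi_{H'})\ge(1-\delta)(1-\Pi_{\gen{H,H'}}).
\]
Join the subgroups in pairs along a binary tree of height $\lceil\log k\rceil$.
\end{proof}

\subsection{Cyclic Subgroups}

It remains to relate invariance under a cyclic subgroup to a single
multiplication by its generator. As in the classical argument for
$\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^2$~\cite{Burger}, we show that an
invariant spectral measure cannot concentrate on small non-zero frequencies.

\begin{lemma}\label{lem:cyclic}
For all $y\in G$ and $f\in U$, we have
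$\norm{f-\Pi_{\gen y}f}^2\le4800\,\norm{\sigma_1(y)f-f}^2$.
\end{lemma}

\begin{proof}
Let $m=400$ and $T_i=\sigma_i(y)$ for $i\in[m]$. For $\theta\in(-1/2,1/2]^m$,
let $\mu(\theta)$ be the squared norm of the component of $f$ in the joint
eigenspace on which each $T_i$ acts as $\exp(2\pi\sqrt{-1}\,\theta_i)$.

Conjugation by $\rho_{ij}$ turns $T_i$ into $T_iT_j$ and fixes $T_l$ for
$l\notin\{i,j\}$. Moreover, $\rho_{ij}f=f$. So, with
$S_{ij}=\sum_{l\notin\{i,j\}}\theta_l^2$, the pairs $(\theta_i,S_{ij})$ and
$(\theta_i+\theta_j,S_{ij})$ have the same distribution under $\mu$, where the
sum is reduced modulo $1$ into $(-1/2,1/2]$. Put $F(a,s)=a^2/(a^2+s)$ and
$F(0,0)=0$. Summing over ordered pairs of distinct indices, we obtain
\begin{equation}\label{eq:test}
 \int\sum_{i\ne j}F(\theta_i+\theta_j,S_{ij})\,d\mu
 =\int\sum_{i\ne j}F(\theta_i,S_{ij})\,d\mu\le m\,\mu(\theta\ne0).
\end{equation}
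The inequality holds because, for each fixed $j$, the terms
$F(\theta_i,S_{ij})$ sum to at most $1$, and they vanish at $\theta=0$.

Call $\theta$ \emph{large} if $|\theta_i|\ge1/4$ for some $i$, and \emph{small}
if it is neither large nor zero. We bound the left integrand for small $\theta$.
No reduction modulo $1$ occurs, and the integrand is invariant under scaling, so
we may assume $\sum_l\theta_l^2=1$. The denominator of
$F(\theta_i+\theta_j,S_{ij})$ is then $1+2\theta_i\theta_j$. Using
$1/(1+z)\ge1-z$ for $z>-1$, we get
\[
 F(\theta_i+\theta_j,S_{ij})
 \ge(\theta_i+\theta_j)^2-4|\theta_i\theta_j|(\theta_i^2+\theta_j^2).
\]
This also holds when the denominator vanishes, since then
$\theta_i+\theta_j=0$. Furthermore,
\begin{gather*}
 \sum_{i\ne j}(\theta_i+\theta_j)^2=2m-4+2\Bigl(\sum_i\theta_i\Bigr)^2\ge2m-4,\\
 \sum_{i\ne j}4|\theta_i\theta_j|(\theta_i^2+\theta_j^2)
 \le8\sum_i|\theta_i|^3\sum_j|\theta_j|\le8\sqrt m.
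\end{gather*}
The integrand is thus at least $2m-4-8\sqrt m\ge3m/2$ for small $\theta$, and it
is non-negative everywhere. Now~\eqref{eq:test} gives
$\frac32\mu(\text{small})\le\mu(\text{small})+\mu(\text{large})$, which implies
$\mu(\theta\ne0)\le3\mu(\text{large})$.

We have $\mu(|\theta_i|\ge1/4)\le\frac12\norm{T_if-f}^2$. The right side does
not depend on $i$, because~\eqref{eq:conj} gives
$\norm{T_if-f}=\norm{T_iT_jf-f}=\norm{T_jf-f}$. Hence, for $H=\gen y$,
\[
 \norm{f-E_1f}^2=\mu(\theta_1\ne0)\le600\,\norm{T_1f-f}^2.
\]
Finally, Lemma~\ref{lem:few} with $B=\emptyset$ shows
$\norm{f-Ef}^2\le2\norm{f-E_1f}^2$, and Lemma~\ref{lem:half} with $B=[w]$ shows
$\norm{f-\Pi_Hf}\le2\norm{f-Ef}$.
\end{proof}

\section{Cayley Circuits for Groups}

We say that a list $y_1,\dots,y_\ell$ of elements of $G$ has \emph{gap}
$\gamma\in(0,1]$ if
\[
 \avg_j\norm{f-\Pi_{\gen{y_j}}f}^2\ge\gamma\norm f^2
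\]
for every $f\in U$ orthogonal to the constants. Such a list yields short paths
between register contents.

\begin{proposition}\label{prop:walk}
Let $N\ge2$ and let $y_1,\dots,y_\ell$ have gap $\gamma$. Then every tuple in
$G^w$ can be transformed into every other tuple by
$\bigO(w^2\gamma^{-1}\log N)$ steps, each of which is a Nielsen move or a move
$r_1\gets r_1y_j$. The implied constant is absolute.
\end{proposition}

\begin{proof}
Let $f\in\mathbb C^{G^w}$ be orthogonal to the constants. The same then holds
for $f_0=Pf$. By Lemma~\ref{lem:cyclic},
\[
 \norm{f_0}^2\le\frac{4800}\gamma\avg_j\norm{\sigma_1(y_j)f_0-f_0}^2
 \le\frac{4800}\gamma
 \Bigl(2\avg_j\norm{\sigma_1(y_j)f-f}^2+8\norm{f-f_0}^2\Bigr).
\]
Let $\pi$ be a uniformly random Nielsen move with probability $1/2$, and
$\sigma_1(y_j)$ for a uniformly random $j$ otherwise. Since
$\norm f^2=\norm{f_0}^2+\norm{f-f_0}^2$, Theorem~\ref{thm:KKN} gives
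$\mathbb E\norm{\pi f-f}^2\ge4\tau\norm f^2$ for some $\tau\in(0,1)$ with
$\tau=\Omega(\gamma/w)$.

Consider the random walk which, in each step, either stays put or applies $\pi$,
with equal probability. Its transition matrix $M=\mathbb E\,(1+\pi)/2$ is doubly
stochastic. By convexity and the parallelogram law,
\[
 \norm{Mf}^2\le\mathbb E\,\norm{(f+\pi f)/2}^2
 =\norm f^2-\tfrac14\mathbb E\norm{\pi f-f}^2\le(1-\tau)\norm f^2.
\]
Every entry of $M^L$ therefore differs from $N^{-w}$ by at most
$(1-\tau)^{L/2}$. For $L>2\tau^{-1}w\ln N$, all entries are positive.
\end{proof}

\subsection{Bounded Width}

Applying the proposition to the generators themselves gives our first version of
the Reachability Lemma.

\begin{theorem}\label{thm:narrow}
For every $\varepsilon>0$ there is a constant $c$ with the following property.
If a group $G$ of order $N\ge2$ is generated by a set $X$ of $k$ elements, then
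every element of $G$ has a program over $X$ with at most $c$ registers and
length at most $c\,k^{1+\varepsilon}\log N$. In particular, length
$\bigO(\log^{2+\varepsilon}N)$ suffices for every generating set.
\end{theorem}

\begin{proof}
Fix an even $w\ge w_0$ with $1-\delta\ge2^{-\varepsilon}$. By
Corollary~\ref{cor:join}, the elements of $X$ form a list with gap
$k^{-1}(2k)^{-\varepsilon}$. Load some $x\in X$ into all $w$ registers. By
Proposition~\ref{prop:walk}, any prescribed tuple is reached after
$\bigO(k^{1+\varepsilon}\log N)$ moves. A Nielsen move is one instruction.
Multiplication by a generator takes two instructions and one auxiliary register.
For the last claim, pass to a generating subset of at most $\log N$ elements.
\end{proof}

\subsection{Almost Logarithmic Size}

To remove the factor $k^{1+\varepsilon}$, we first replace $X$ by a redundant
list of generators. The construction combines sparse products, familiar from
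error-correcting codes~\cite{Spielman}, with the random subproducts
of~\cite{BCFLS}. Let $\beta=10^{-4}$. We call a list of $\ell\ge1/\beta$
elements \emph{robust} if it still generates $G$ after any set of at most
$\beta\ell$ entries is deleted.

\begin{lemma}\label{lem:robust}
Let $G$ be a group of order $N\ge4$ with a generating set $X$. There is a
program over $X$ of length $\bigO(\log N\,(\log\log N)^2)$ which computes a
robust list of $\ell=\lceil10^4\log N\rceil$ elements.
\end{lemma}

\begin{proof}
We may assume $X=\{x_1,\dots,x_k\}$ with $k\le\log N$. We first compute the
identity $x_1^N$ by repeated squaring, so that empty products are available.
Below, we use the Chernoff bound: a binomial variable with mean at least $\nu$
is less than $\nu/2$ with probability at most $e^{-\nu/8}$.

For each $s\in\{1,2,4,\dots\}$ with $s\le k$, choose
$q_s=200s\lceil\log2k\rceil$ independent random subsets of $[k]$, each
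containing every index independently with probability $1/(2s)$. Let
$I\subseteq[k]$ satisfy $s\le|I|<2s$. A random subset meets $I$ in exactly one
index with probability at least $\frac12(1-\frac1{2s})^{2s-1}>\frac16$. The
probability that fewer than $q_s/12$ of the subsets do so is at most
$e^{-q_s/48}\le(2k)^{-4s}$. There are at most $k^{2s}$ such sets $I$, so with
probability at least $15/16$ this happens for none of them. With probability at
least $1/2$, the total size of the subsets is at most twice its expectation, and
hence $\bigO(k\log2k)$. Fix a choice with both properties.

For each chosen subset, multiply the corresponding generators in order, and call
the resulting list $Z_s$. All the lists together cost $\bigO(k\log^22k)$
instructions. If $H$ is a proper subgroup, then $I=\{i\mid x_i\notin H\}$ is
non-empty. A product with exactly one factor outside $H$ lies outside $H$. So,
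for some $s$, at least a twelfth of the entries of $Z_s$ lie outside $H$.

Next, choose entries $z_s$ of $Z_s$ and bits $e_s$ uniformly and independently,
and let $y=\prod_sz_s^{e_s}$. Suppose that some $z_s$ lies outside $H$, and take
the first such $s$. Whatever the other bits are, at most one value of $e_s$
gives $y\in H$. Hence $\Pr[y\notin H]\ge1/24$ for every proper subgroup $H$.

Let $y_1,\dots,y_\ell$ be independent copies of $y$. They cost
$\bigO(\ell\log2k)$ further instructions. Fix at least $\ell/2$ positions and
reveal their entries in order. As long as the subgroup generated so far is
proper, the next entry at least doubles its order with probability at least
$1/24$. At most $\log N\le\ell/96$ doublings are needed. These entries thus fail
to generate $G$ with probability at most $e^{-\ell/384}$. There are at most
$(e/\beta)^{\beta\ell}<e^{\ell/384}$ ways to delete at most $\beta\ell$
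positions, so some outcome is robust.
\end{proof}

If the projections $\Pi_{\gen{y_j}}$ commuted, we could diagonalize them
simultaneously, and a robust list would have gap $\beta$. With
$\bigO(\log\ell)$ registers they commute well enough for this argument. The
proof applies them one after another, as is common for almost commuting
measurements in quantum information theory.

\begin{lemma}\label{lem:gap}
If $y_1,\dots,y_\ell$ is robust and $\delta\le1/(8\ell^2)$, then the list has
gap $\beta/2$.
\end{lemma}

\begin{proof}
Write $\Pi_j=\Pi_{\gen{y_j}}$ and $Q_j=1-\Pi_j$. Proposition~\ref{prop:angle}
implies $\norm{Q_l\Pi_j\Pi_l}\le\delta$ for all $j,l$. For every $v\in U$, it
follows that
\begin{equation}\label{eq:split}
 \Bigl|\norm{Q_j\Pi_lv}^2+\norm{Q_jQ_lv}^2-\norm{Q_jv}^2\Bigr|
 \le2\,|\langle\Pi_j\Pi_lv,Q_lv\rangle|
 \le2\delta\norm{\Pi_lv}\norm{Q_lv}\le\delta\norm v^2.
\end{equation}

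Let $f\in U$ be a unit vector orthogonal to the constants. We split $f$ into
pieces in $\ell$ rounds. In round $l$, each piece $v$ is replaced by $\Pi_lv$
and $Q_lv$. In the end there is one piece $f_J$ for each $J\subseteq[\ell]$,
where $J$ records the rounds in which $Q_l$ was chosen. After every round, the
squared norms of the pieces sum to $1$, and all pieces are orthogonal to the
constants.

Apply~\eqref{eq:split} to the rounds before round $j$. Then apply it to the
rounds after round $j$, starting from the pieces for which $\Pi_j$ was chosen;
these are annihilated by $Q_j$. We obtain
\begin{equation}\label{eq:rounds}
 \sum_{J\ni j}\norm{f_J}^2\le\norm{Q_jf}^2+\ell\delta
 \qquad\text{and}\qquad
 \sum_{J\not\ni j}\norm{Q_jf_J}^2\le\ell\delta.
\end{equation}

If $|J|\le\beta\ell$, the elements $y_j$ with $j\notin J$ generate $G$. Since
$(1-\delta)^{\lceil\log\ell\rceil}\ge1/2$, Corollary~\ref{cor:join} gives
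$\norm{f_J}^2\le2\sum_{j\notin J}\norm{Q_jf_J}^2$. By the second inequality
in~\eqref{eq:rounds}, the squared norms of these pieces sum to at most
$2\ell^2\delta\le1/4$. Thus, the pieces with $|J|>\beta\ell$ contribute at least
$3/4$. Summing the first inequality in~\eqref{eq:rounds} over $j$ now yields
\[
 \sum_j\norm{Q_jf}^2\ge\sum_J|J|\,\norm{f_J}^2-\ell^2\delta
 \ge\tfrac34\beta\ell-\tfrac18\ge\tfrac12\beta\ell.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:short}
Let $G$ be a group of order $N\ge4$ with a generating set $X$. Every element of
$G$ has a program over $X$ of length $\bigO(\log N\,(\log\log N)^2)$.
\end{theorem}

\begin{proof}
Compute and store the list of Lemma~\ref{lem:robust}. Let $w\ge w_0$ be the
least even integer with $2^{-w/5}\le1/(8\ell^2)$. Then $w=\bigO(\log\log N)$,
and the list has gap $\beta/2$ by Lemma~\ref{lem:gap}. Load a generator into $w$
new registers. By Proposition~\ref{prop:walk}, any prescribed tuple is reached
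after $\bigO(w^2\log N)$ moves, each of which is now a single instruction.
\end{proof}

No bound below $\log N$ is possible: in $(\mathbb Z/2\mathbb Z)^k$, a program
for the sum of the standard basis has to load all $k=\log N$ basis vectors.

\section{Parallel Algorithms for Cayley Semigroup Membership}

We now turn programs into Boolean circuits. The next proposition is the repeated
squaring argument of~\cite{BKLM,F18} with a variable branching factor. We
include the proof for completeness.

\begin{proposition}\label{prop:boolean}
Let $\vV$ be a class of semigroups, and let $w$ and $c$ be constants. Suppose
that, for all $S\in\vV$ of size $N\ge2$ and all $X\subseteq S$, each element of
$\gen X$ has a program over $X$ with $w$ registers and length $\bigO(\log^cN)$.
Then $\CSM(\vV)$ is in $\NTISP(\polylog n,\log n)$. Moreover, for every
$d=d(n)\ge1$, it has circuits of depth $\bigO(d)$ and size
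$d\cdot n^{\bigO((\log n)^{c/d})}$.
\end{proposition}

\begin{proof}
Let $L=\bigO(\log^cN)$ bound the length. Then $t\in\gen X$ if and only if, for
some $x\in X$, a tuple containing $t$ can be reached from $(x,\dots,x)\in S^w$
by at most $L$ instructions. Allowing more instructions does not change the
answer. A machine can guess the instructions one at a time, storing only the
current tuple and a counter. This proves the first claim.

For each pair of tuples, reachability by at most one instruction is decided in
constant depth and polynomial size. Let $b=\lceil L^{1/d}\rceil$. Reachability
by at most $b^{i+1}$ instructions is an OR, over $N^{w(b-1)}$ choices of
intermediate tuples, of an AND of $b$ reachability predicates for $b^i$
instructions. We need $d$ such stages, each of depth $2$ and size $N^{\bigO(b)}$.
\end{proof}

\begin{theorem}\label{thm:main}
The problem $\CSM(\vG)$ is in $\NTISP(\polylog n,\log n)$, and hence in $\FOLL$.
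It is also decided by
\begin{enumerate}
\item circuits of constant depth and size $2^{\bigO(\log^{1+\varepsilon}n)}$,
  for every fixed $\varepsilon>0$;
\item circuits of depth $2$ and size $2^{\bigO(\log^2n\,(\log\log n)^2)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:narrow} to the subgroup $\gen X$; if this subgroup is
trivial, one instruction suffices. The hypothesis of
Proposition~\ref{prop:boolean} then holds with $c=3$. The choice
$d=\lceil\log\log n\rceil$ gives polynomial size, and
$d=\lceil3/\varepsilon\rceil$ gives the first item.

For the second item, we use the simulation of~\cite{F18} with the bound
$L=\bigO(\log N\,(\log\log N)^2)$ of Theorem~\ref{thm:short}. Consider all
sequences of at most $L$ elements in which each element is marked either as a
generator or as the product of two specified earlier elements. There are
$N^{\bigO(L)}$ marked sequences. For each of them, one AND gate checks the
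relevant bits of $X$ and of the table, and checks that the last element is $t$.
An OR gate collects the results.
\end{proof}

Stober, Thumm and Wei\ss~\cite{STW} proved that a variety $\vV$ has the
poly-logarithmic circuits property if and only if it includes none of three
varieties: the left-regular bands, the right-regular bands, and the variety
defined by $x^2=xyx=0$. For such $\vV$, their reduction to groups shows the
following. If the groups in $\vV$ have programs of poly-logarithmic length with
a bounded number of registers, then so do all semigroups in $\vV$.
Theorem~\ref{thm:narrow} supplies this hypothesis, and
Proposition~\ref{prop:boolean} gives our last result.

\begin{corollary}\label{cor:varieties}
Let $\vV$ be a variety with the poly-logarithmic circuits property. Then
$\CSM(\vV)$ is in $\FOLL$, and it has constant-depth circuits of size
$2^{\bigO(\log^{1+\varepsilon}n)}$ for every $\varepsilon>0$.
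\end{corollary}

\section{Summary and Outlook}

We showed that elements of finite groups have Cayley circuits of bounded width
and poly-logarithmic size, as well as Cayley circuits of almost logarithmic
size. The first result removes the solvability assumption from the known $\FOLL$
algorithms. The second determines the optimal exponent in the Reachability
Lemma.

We do not know whether the factor $(\log\log N)^2$ can be removed, or whether
bounded width and almost logarithmic size can be achieved together. Our
constants are large, and we have not tried to optimize them.
Corollary~\ref{cor:varieties} uses the structure of varieties, so Fleischer's
question remains open for arbitrary classes of semigroups. Finally, it is still
unknown whether $\CSM(\vG)$ is in $\AC^0$. By Theorem~\ref{thm:main}, a lower
bound valid for all constant depths cannot reach
$2^{\log^{1+\varepsilon}n}$ for any $\varepsilon>0$.

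\end{document}
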